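\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Uniform multiplication of sections on toric varieties]
{Uniform multiplication of sections on toric varieties and syzygies}
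\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oda's problem concerns the surjectivity of the map
$H^0(L)\otimes H^0(L')\to H^0(L\otimes L')$ for nef line bundles on a toric variety.
We show that on every complete toric variety this map is surjective as soon as $L'$ has
degree at least $720\,d\log^2(5d)$ on the invariant curves, where $d$ is the Iitaka
dimension of $L$. The bound involves neither the size of $L$ nor the singularities, and
its order is optimal up to the logarithmic factor. The proof rests on a rounding theorem
of Koml\'os type that is valid in all lattice polytopes. We apply the result to syzygies.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

Two nef line bundles $L$ and $L'$ on a complete toric variety $X$ determine lattice
polytopes $P$ and $Q$. The multiplication map
\begin{equation}\label{eq:mult}
H^0(X,L)\otimes H^0(X,L')\longrightarrow H^0(X,L\otimes L')
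\end{equation}
is surjective exactly when each lattice point of $P+Q$ is the sum of a lattice point of $P$
and a lattice point of $Q$. Oda \cite{O} asked whether this always happens if $X$ is smooth
and $L'$ is ample. On singular varieties it can fail, and the problem becomes how positive
$L'$ has to be. We determine, up to a logarithmic factor, the degree on invariant curves
that makes $L'$ work for all nef $L$ at once.

\subsection{Oda's problem and long edges}
Oda's question has a positive answer on surfaces \cite{Fa, HNPS}. The case $L=L'$ has
recently been proved for smooth threefolds \cite{CL} and is open in general; see \cite{HHu}
for its present status.

For arbitrary singularities the known criteria are of two kinds. Let $n=\dim X$. The first
kind concerns a single bundle: Gubeladze \cite{Gu} proved that an ample bundle of degree at
least $4n(n+1)$ on every invariant curve is normally generated, and Haase and Hofmann
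\cite{HHo} lowered this to $2n(n+1)$. The second kind concerns pairs, and measures $L'$
against $L$: the map \eqref{eq:mult} is surjective if $L'\cdot C\ge n\,(L\cdot C)$ for all
invariant curves $C$ \cite{HHo}; see \cite{HSS} for related criteria that come from
multigraded regularity. Here the requirement on $L'$ grows with $L$. These results leave the
following question unanswered.

\begin{question}\label{q:uniform}
Is there a number $t$, depending only on the dimension, such that \eqref{eq:mult} is
surjective for every nef $L$ whenever $L'$ has degree at least $t$ on all invariant curves?
If so, how fast does $t$ have to grow?
\end{question}

For $d\ge1$ put
$$
c(d)=720\,d\,\log^2(5d).
$$

\begin{theorem}\label{thm:main}
Let $L$ and $L'$ be nef line bundles on a complete toric variety $X$, and let $L$ have Iitaka
dimension at most $d$. Suppose that $L'\cdot C\ge c(d)$ for every invariant curve $C$ with
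$L\cdot C>0$. Then the multiplication map \eqref{eq:mult} is surjective.
\end{theorem}

The number $c(d)$ cannot be replaced by $d-2$, by Example \ref{ex:lower}. So the first part of
Question \ref{q:uniform} has a positive answer, and the least possible $t$ in dimension $n$ is
$n^{1+o(1)}$. We do not know whether the factor $\log^2 d$ can be removed. Theorem
\ref{thm:main} also does not answer Oda's original question, in which $L'$ is merely ample.

We prove a statement about real points that is stronger than Theorem \ref{thm:main}: the
translates of $Q$ by the lattice points of $P$ cover all of $P+Q$ (Theorem \ref{thm:cover}).

\subsection{Rounding}
The difficulty is that nothing is assumed about the size of $P$. If $P$ is small, a point of
$P$ can be rounded to a vertex. If $P$ is large and the point lies deep inside, it can be
rounded in a lattice parallelepiped. A general lattice polytope is thick in some places and
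directions and thin in others. Moving to a facet and arguing by induction on the dimension
loses too much, because the errors of $d$ steps add up. Our substitute is the following
theorem, which is independent of toric geometry.

\begin{theorem}\label{thm:round}
Let $M$ be a lattice in a Euclidean space of dimension $d\ge1$. Let $P$ be a lattice polytope
such that the primitive lattice vector along each edge of $P$ has norm at most $1$. Let
$a_1,\dots,a_m$, $m\ge1$, be vectors of norm at most $1$. Then for every $x_0\in P$ there is a
point $p\in P\cap M$ with
$$
|\ip{a_i}{p-x_0}|\le 90\log^2\bigl(6(m+d)\bigr)\qquad\text{for } i=1,\dots,m.
$$
\end{theorem}

If $P$ is a parallelepiped with primitive edges this is the setting of the Koml\'os problem in
discrepancy theory, where Banaszczyk \cite{Ban} obtained a better power of the logarithm. In
Theorem \ref{thm:round} the facets of $P$ are arbitrary, and $p$ has to satisfy all of their
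inequalities exactly.

To prove it we minimize over $P$ a potential that penalizes distance from $x_0$ and rewards
membership in a small face. We then show that the face containing the minimizer is so wide
around it that ordinary lattice rounding stays inside. Several ingredients are borrowed from
discrepancy theory. Exponential potentials that account for the remaining variance go back to
pessimistic estimators \cite{Ra}. Random walks that stick to the facets they hit were used by
Lovett and Meka \cite{LM}, and our iteration of such walks is modelled on iterated partial
colouring \cite{Sp}. The last step is a randomized form of the nearest plane method
\cite{Bab, Kl}.

\subsection{Syzygies}
For a nef line bundle $L$ let $\cM_L$ be the kernel of the evaluation map
$H^0(X,L)\otimes\cO_X\to L$. Theorem \ref{thm:main} says that $H^1(X,\cM_L\otimes L')=0$. In
Section \ref{sec:syz} we extend this to tensor products.

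\begin{theorem}\label{thm:syz}
Let $L_1,\dots,L_q$ be nef line bundles of Iitaka dimension at most $d$ on a complete toric
variety $X$. Let $L'$ be a nef line bundle with $L'\cdot C\ge q\,c(d)$ for every invariant curve
$C$ on which some $L_i$ has positive degree. Then
$$
H^j(X,\cM_{L_1}\otimes\dots\otimes\cM_{L_q}\otimes L')=0\qquad\text{for all } j>0.
$$
\end{theorem}

The proof uses the dictionary of Bondal \cite{Bo} and of Fang, Liu, Treumann and Zaslow
\cite{FLTZ}, which replaces nef line bundles by constant sheaves on polytopes and tensor product
by convolution. Because our covering theorem holds at all real points, it places a certain
complex of constructible sheaves in the heart of the standard $t$-structure. The vanishing then
follows from the left exactness of convolution.

\section{Conventions and background}
Varieties are defined over $\bC$, and logarithms are natural.

\subsection{Convex geometry}\label{sec:convex}
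Let $M$ be a lattice and $M_\bR=M\otimes_\bZ\bR$. A polytope in $M_\bR$ may have arbitrary real
vertices; it is a \emph{lattice polytope} if they lie in $M$. For a polytope $P$ and a linear
functional $\eta$ we write $h_P(\eta)$ for the maximum of $\eta$ on $P$, and $P^\eta$ for the
face on which it is attained. The \emph{direction space} of a face is the linear subspace
parallel to its affine hull. It is spanned by the directions of the edges of that face. If $K$
is a polytope with $0$ in its interior, its gauge $\|v\|_K=\min\{s\ge0: v\in sK\}$ is convex and
positively homogeneous, though not necessarily even.

A \emph{convex body} is a compact convex set with nonempty interior.

\begin{theorem}[John \cite{J}]\label{thm:john}
A convex body $K\subset\bR^d$ is contained in a unique ellipsoid of least volume. Suppose that
this ellipsoid is the ball with centre $y$ and radius $R$. Then there are $m\le d(d+3)/2$ unit
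vectors $u_i$ with $y+Ru_i\in K$, and numbers $\gamma_i>0$, such that
$$
\sum_i\gamma_i=d,\qquad \sum_i\gamma_iu_i=0,\qquad
\sum_i\gamma_i\ip{u_i}{v}u_i=v\quad\text{for all } v\in\bR^d.
$$
\end{theorem}

We call $y$ the \emph{centre} of $K$ and denote it by $\operatorname{cen}(K)$. It lies in $K$, by
the second identity. It is also continuous in $K$ for the Hausdorff metric. Indeed, if $K_j\to K$,
then the minimal ellipsoids of the $K_j$ eventually contain a fixed ball and their volumes tend to
the minimal volume for $K$. They therefore form a bounded sequence, and by uniqueness every limit
point is the minimal ellipsoid of $K$.

\subsection{Martingales}\label{sec:mart}
Let $V$ be a Euclidean space and $(B_t)_{0\le t\le1}$ a standard Brownian motion in $V$. We call a
process $Z$ \emph{admissible} if
$$
Z_t=\int_0^tH_s\,dB_s,
$$
where $H_s\in\operatorname{End}(V)$ is progressively measurable and has operator norm at most $1$.
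Such a process is a continuous martingale. We need two facts, for which see \cite{RY}. For $b\in V$
the real martingale $\ip{b}{Z_t}$ has quadratic variation $S=\int_0^1|H_s^*b|^2\,ds\le|b|^2$ at time
$1$, and
\begin{equation}\label{eq:ito}
\bE\,\ip{b}{Z_1}^2=\bE\,S,\qquad\qquad \bE\exp\bigl(2\ip{b}{Z_1}-2S\bigr)=1 .
\end{equation}
We write $g$ for a standard Gaussian vector in $V$, so that $g$ has the law of $B_1$. If
$a_1,\dots,a_r$ have norm at most $1$, then $\bE\max_i\ip{a_i}{g}\le\sqrt{2\log r}$.

\subsection{Toric varieties}\label{sec:toric}
The following facts can be found in \cite[Chapters 4, 6 and 9]{CLS}. Let $X$ be a complete normal
toric variety with character lattice $M$. We equip line bundles with torus linearizations. A line
bundle is nef if and only if it has nonnegative degree on the invariant curves. In that case it is
globally generated and has no higher cohomology. A nef bundle $L$ has a lattice polytope $P$, whose
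dimension is the Iitaka dimension of $L$, and $H^0(X,L)$ has a basis of weight vectors indexed by
$P\cap M$. Tensor product of nef bundles corresponds to Minkowski sum, and multiplication of these
basis vectors corresponds to addition in $M$.

Let $\eta$ be a linear functional, and let $Y\subset X$ be the orbit closure of the cone that has
$-\eta$ in its relative interior. Then the polytope of $L|_Y$ is a lattice translate of $P^\eta$. If
$Y$ is a curve, then $L\cdot Y$ is the lattice length of $P^\eta$.

\section{Nef line bundles and long polytopes}
This section translates the hypothesis of Theorem \ref{thm:main} into a condition on polytopes. The
condition makes sense for real polytopes, and it survives slicing.

\begin{definition}\label{def:long}
Let $P\subset M_\bR$ be a lattice polytope, $Q\subset M_\bR$ a polytope, and $t>0$. We say that $Q$ is
\emph{$t$-long over $P$} if the following holds: whenever $P^\eta$ is an edge, with primitive vector
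$e\in M$, the segment $[0,te]$ is a Minkowski summand of $Q^\eta$.
\end{definition}

The condition is unchanged by real translations of $Q$ and lattice translations of $P$. If $Q$ is
$t$-long over $P$, then it is $t'$-long for $0<t'\le t$, and $sQ$ is $st$-long for $s>0$.

\begin{proposition}\label{prop:dictionary}
Let $L$ and $L'$ be nef line bundles on a complete toric variety, with polytopes $P$ and $Q$. If
$L'\cdot C\ge t$ for every invariant curve $C$ with $L\cdot C>0$, then $Q$ is $t$-long over $P$.
\end{proposition}

\begin{proof}
Degrees are integers, so we may assume that $t$ is an integer. Let $P^\eta$ be an edge with primitive
vector $e$, and let $Y$ be the orbit closure attached to $\eta$ in Section \ref{sec:toric}. Then $L|_Y$
is a positive power of a nef line bundle $H$ on $Y$ with polytope $[0,e]$. On an invariant curve
$C\subset Y$ the degree of $H$ is $0$ or $1$, and in the second case $L\cdot C>0$. Hence
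$L'|_Y\otimes H^{-t}$ is nef. Its polytope, added to $[0,te]$, gives a translate of $Q^\eta$.
\end{proof}

\begin{lemma}\label{lem:segments}
Let $Q$ be $t$-long over $P$, let $\eta$ be any linear functional, and let $e$ be the primitive vector
of an edge of $P^\eta$. Then $Q^\eta$ contains a translate of $[0,te]$.
\end{lemma}

\begin{proof}
Write the edge as $P^\zeta$. For small $s>0$ we have $P^{\eta+s\zeta}=P^\zeta$ and
$Q^{\eta+s\zeta}\subset Q^\eta$. Now apply Definition \ref{def:long} to $\eta+s\zeta$.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $Q$ be $t$-long over $P$. Assume that $0\in P$, let $V$ be the linear span of $P$, and assume that
$Q\cap V$ is nonempty. Then $Q\cap V$ is $t$-long over $P$ inside $V$, with respect to the lattice
$M\cap V$, and it has nonempty interior in $V$.
\end{lemma}

\begin{proof}
Let $\eta$ be a functional on $V$ such that $P^\eta$ is an edge with primitive vector $e$. By linear
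programming duality, $\eta$ extends to a functional $\tilde\eta$ on $M_\bR$ whose maximum on $Q$ is
attained on $Q\cap V$. Then $(Q\cap V)^\eta=Q^{\tilde\eta}\cap V$. Since $P^{\tilde\eta}=P^\eta$, there
is a polytope $R$ with $Q^{\tilde\eta}=R+[0,te]$. As $e\in V$, it follows that
$(Q\cap V)^\eta=(R\cap V)+[0,te]$. This proves the first claim. The second follows from Lemma
\ref{lem:segments} with $\eta=0$, because the edge directions of $P$ span $V$.
\end{proof}

The following well-known simplices (compare \cite{EW}) give the lower bound stated in the Introduction.

\begin{example}\label{ex:lower}
Let $d\ge3$. Let $P\subset\bR^d$ be the simplex whose vertices are $v_0=0$, the first $d-1$ unit vectors
$v_1,\dots,v_{d-1}$, and $v_d=(1,\dots,1,d)$. If a lattice point of $P$ had last coordinate $k$ with
$0<k<d$, its barycentric coordinates would add up to at least $k/d+(d-1)(1-k/d)>1$. So the vertices are
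the only lattice points of $P$. Now
$$
z=(1,\dots,1)=\tfrac{d-2}{d}\,v_0+\tfrac{d-1}{d}\,(v_1+\dots+v_{d-1})+\tfrac1d\,v_d
$$
lies in $(d-1)P$, and all of its coefficients are smaller than $1$. Thus $z-v_i\notin(d-2)P$ for every
$i$. If $L$ is the ample bundle with polytope $P$, then $L'=L^{d-2}$ has degree at least $d-2$ on all
invariant curves, and \eqref{eq:mult} is not surjective.
\end{example}

\section{Rounding in lattice polytopes}\label{sec:round}
Our aim here is Theorem \ref{thm:round}. We begin with a criterion for a polytope to be wide in the
Gaussian sense. No lattice is involved at this stage.

\subsection{A criterion for Gaussian width}
Let $V\ne0$ be a Euclidean space and let $K\subset V$ be a polytope with $0$ in its interior. For
$u\in K$ consider the smallest face of $K$ that contains $u$, and let $\nu_u$ be the orthogonal
projection onto the orthogonal complement of its direction space. Thus $\nu_u=0$ at interior points, and
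$\nu_u$ is the identity at vertices.

We fix vectors $b_1,\dots,b_r\in V$ of norm at most $1$, weights $w_i\ge0$ with $\sum_iw_i=1$, and an
integer $J\ge1$. We put $\alpha=1/(28J)$ and assume that
\begin{equation}\label{eq:stable}
\sum_{i}w_i\exp\bigl(\alpha\ip{b_i}{u}-|\nu_ub_i|^2\bigr)\ \ge\ 1\qquad\text{for all } u\in K.
\end{equation}
For an admissible process $Z$ we define
$$
\cE(Z)=\sum_iw_i\,\bE\,\ip{b_i}{Z_1}^2 .
$$

\begin{lemma}\label{lem:split}
Assume \eqref{eq:stable}. Every admissible process $Z$ is a sum $Z=U+Z'$ of admissible processes such
that $U_1\in\frac1{4J}K$ and $\cE(Z')\le\frac13\cE(Z)$.
\end{lemma}

\begin{proof}
Write $dZ_t=H_t\,dB_t$. We construct a process $Y$ in $K$ that follows $4JZ$, except that it never
leaves a face once it has reached it. Put $T_0=0$ and $Y_0=0$. Suppose that $Y$ has been defined up to a
stopping time $T_k$, and let $G$ be the smallest face of $K$ containing $Y_{T_k}$. For $t\ge T_k$ put
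$$
Y_t=Y_{T_k}+4J\,(1-\nu_{Y_{T_k}})(Z_t-Z_{T_k})
$$
until the first time $T_{k+1}$ at which this point lies on the relative boundary of $G$. If there is no
such time, put $T_{k+1}=1$. The path is continuous and lies in the affine hull of $G$, so it remains in
$G$. The dimension of the face drops at every exit, so after at most $\dim V+1$ steps $Y$ is defined on
$[0,1]$. By construction $Y_t\in K$, and the image of $\nu_{Y_t}$ increases with $t$.

Put $U=Y/(4J)$ and $Z'=Z-U$. Then
$$
U_t=\int_0^t(1-\nu_{Y_s})H_s\,dB_s,\qquad Z'_t=\int_0^t\nu_{Y_s}H_s\,dB_s ,
$$
so both processes are admissible. Let
$$
k_i=|\nu_{Y_1}b_i|^2\in[0,1],\qquad \kappa=\sum_iw_i\,\bE\,k_i .
$$
For all $s$ we have $|H_s^*\nu_{Y_s}b_i|^2\le|\nu_{Y_s}b_i|^2\le k_i$. The first identity in
\eqref{eq:ito} therefore gives
\begin{equation}\label{eq:residual}
\cE(Z')\le\kappa .
\end{equation}

Next we bound $\kappa$ by means of \eqref{eq:stable}. Let $X_i=\alpha\ip{b_i}{Y_1}=\ip{b_i/7}{U_1}$, and
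let $S_i\le1/49$ be the quadratic variation of $\ip{b_i/7}{U_t}$ at time $1$. By \eqref{eq:ito},
$$
\sum_iw_i\,\bE\,S_i=\tfrac1{49}\,\cE(U),\qquad \bE\,e^{2X_i-2S_i}=1 .
$$
The inequality between arithmetic and geometric means gives
$$
e^{X_i-k_i}\le\tfrac12\,e^{2X_i-2S_i}+\tfrac12\,e^{2S_i-2k_i}.
$$
Apply \eqref{eq:stable} with $u=Y_1$ and take expectations. We obtain
$$
1\le\sum_iw_i\,\bE\,e^{2S_i-2k_i}.
$$
In the ranges at hand $e^{2S_i}\le1+4S_i$ and $e^{-2k_i}\le1-\frac45k_i$, so that
$e^{2S_i-2k_i}\le1+4S_i-\frac45k_i$. It follows that
$$
\kappa\le\tfrac5{49}\,\cE(U)\le\tfrac18\,\cE(U).
$$
On the other hand $U=Z-Z'$, so $\cE(U)\le2\cE(Z)+2\cE(Z')\le2\cE(Z)+2\kappa$ by \eqref{eq:residual}.
Hence $\kappa\le\frac14\cE(Z)+\frac14\kappa$, that is, $\kappa\le\frac13\cE(Z)$. A second use of
\eqref{eq:residual} gives the lemma.
\end{proof}

\begin{proposition}\label{prop:gauss}
Assume \eqref{eq:stable}. Suppose that there is an $\epsilon>0$ with $3^{-J}\le\epsilon^3$ such that
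\begin{equation}\label{eq:nondeg}
\sum_iw_i\ip{b_i}{v}^2\ge\epsilon\,|v|^2\qquad\text{for all } v\in V .
\end{equation}
Then $\bE\,\|g\|_K\le\frac13$.
\end{proposition}

\begin{proof}
We first find a small ball inside $K$. Let $u$ be a boundary point of $K$. The image of $\nu_u$ contains
a unit vector, so \eqref{eq:nondeg} gives $\sum_iw_i|\nu_ub_i|^2\ge\epsilon$. Since $e^{-s}\le1-s/2$ for
$s\in[0,1]$, condition \eqref{eq:stable} yields
$$
1\le e^{\alpha|u|}\bigl(1-\tfrac\epsilon2\bigr)\le e^{\alpha|u|-\epsilon/2}.
$$
Thus $|u|\ge\epsilon/(2\alpha)$, and consequently
\begin{equation}\label{eq:inradius}
\|v\|_K\le\frac{2\alpha}{\epsilon}\,|v|\qquad\text{for all } v\in V .
\end{equation}

The Brownian motion $B$ is admissible and $\cE(B)\le1$. Apply Lemma \ref{lem:split} to $B$, then to the
remainder $Z'$, and so on, $J$ times in all. This gives
$$
B_1=U^{(1)}_1+\dots+U^{(J)}_1+W_1,\qquad \|U^{(j)}_1\|_K\le\frac1{4J},\qquad \cE(W)\le3^{-J}\le\epsilon^3 .
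$$
By \eqref{eq:nondeg} we have $\bE|W_1|^2\le\epsilon^2$. By \eqref{eq:inradius} this implies
$\bE\|W_1\|_K\le2\alpha\le\frac1{14}$. Therefore $\bE\|B_1\|_K\le\frac14+\frac1{14}<\frac13$.
\end{proof}

\subsection{Finding the lattice point}
The next lemma compares the error of randomized nearest plane rounding with a Gaussian vector.

\begin{lemma}\label{lem:plane}
Let $e_1,\dots,e_k$ be a basis of a Euclidean space $V$ with $|e_j|\le1$, and let $v\in V$. There is a
random vector $\xi$, taking finitely many values in $v+\bZ e_1+\dots+\bZ e_k$, such that
$$
\bE\,\phi(\xi)\le\sqrt{\pi/2}\;\bE\,\phi(g)
$$
for every convex, positively homogeneous function $\phi$ on $V$.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_k$ be the orthonormal basis obtained by the Gram--Schmidt process. Then $e_j$ lies in
the span of $f_1,\dots,f_j$, and $0<\ip{e_j}{f_j}\le1$. We choose random integers
$n_k,n_{k-1},\dots,n_1$ in this order. Once $n_k,\dots,n_{j+1}$ are known, the possible values of
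$$
\xi_j=\Bigl\langle v+\sum_{l\ge j}n_le_l,\ f_j\Bigr\rangle
$$
form an arithmetic progression with step at most $1$. Choosing between two consecutive terms that enclose
$0$, we can arrange that $|\xi_j|\le1$ and that $\xi_j$ has conditional mean zero. Put
$\xi=v+\sum_ln_le_l=\sum_j\xi_jf_j$.

Given $\xi$, choose independent signs $\sigma_j\in\{\pm1\}$ with means $\xi_j$. For every nonempty set
$I$ of indices,
$$
\bE\prod_{j\in I}\sigma_j=\bE\prod_{j\in I}\xi_j=0,
$$
as one sees by conditioning on all choices made before that of $\xi_{\min I}$. So, unconditionally, the
$\sigma_j$ are independent uniform signs. Let $g_1,\dots,g_k$ be standard real Gaussians, independent of
each other and of all previous choices. Then $g=\sum_j\sigma_j|g_j|f_j$ is a standard Gaussian vector,
and $\bE[\,g\mid\xi\,]=\sqrt{2/\pi}\;\xi$. Jensen's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:round}]
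Append an orthonormal basis to the list $a_1,\dots,a_m$, and then append the negatives of all these
vectors. We obtain a list $a_1,\dots,a_r$ with $r=2(m+d)\ge4$. Put
$$
\lambda=\log(3r),\qquad \epsilon=\frac1{3r},\qquad
J=\Bigl\lceil\frac{3\lambda}{\log3}\Bigr\rceil,\qquad \alpha=\frac1{28J},
$$
so that $3^{-J}\le\epsilon^3$. For $x\in P$ let $\tau_x$ be the orthogonal projection onto the direction
space of the smallest face of $P$ containing $x$. Define
$$
\Phi(x)=\sum_{i=1}^r\exp\bigl(\alpha\ip{a_i}{x-x_0}+|\tau_xa_i|^2\bigr).
$$
The numbers $|\tau_xa_i|$ can only drop on passing to a smaller face. Hence $\Phi$ is lower
semicontinuous on $P$, and it attains its minimum at some point $x$. As $\Phi(x)\le\Phi(x_0)\le3r$, each
summand of $\Phi(x)$ is at most $3r$, and so
\begin{equation}\label{eq:first}
\ip{a_i}{x-x_0}\le\lambda/\alpha=28J\lambda\qquad\text{for } i=1,\dots,r.
\end{equation}

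Let $F$ be the face of $P$ that has $x$ in its relative interior. We claim that there is a point
$p\in F\cap M$ with
\begin{equation}\label{eq:second}
\ip{a_i}{p-x}\le3\sqrt{2\log r}\qquad\text{for } i=1,\dots,r.
\end{equation}
If $F$ is a vertex, take $p=x$. Otherwise let $V$ be the direction space of $F$, let $K=F-x$, let
$b_i=\tau_xa_i$, and let $w_i$ be the $i$-th summand of $\Phi(x)$ divided by $\Phi(x)$. We check the
hypotheses of Proposition \ref{prop:gauss}.

For $u\in K$ we have $\ip{a_i}{u}=\ip{b_i}{u}$ and $|\tau_{x+u}a_i|^2=|b_i|^2-|\nu_ub_i|^2$. The left side
of \eqref{eq:stable} is therefore $\Phi(x+u)/\Phi(x)$, which is at least $1$ by minimality. Next, the two
summands of $\Phi(x)$ that belong to a pair of opposite vectors add up to at least $2$, so their weights
add up to at least $2/(3r)\ge\epsilon$. Applying this to the orthonormal basis in our list gives
\eqref{eq:nondeg}. We conclude that $\bE\|g\|_K\le\frac13$.

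Choose a basis $e_1,\dots,e_k$ of $V$ among the primitive edge vectors of $F$, and choose a vertex $p_0$
of $F$. Apply Lemma \ref{lem:plane} with $v=p_0-x$ and
$$
\phi(u)=\|u\|_K+\frac{\max_i\ip{b_i}{u}}{3\sqrt{2\log r}} .
$$
It gives $\bE\,\phi(\xi)\le\frac23\sqrt{\pi/2}<1$. Fix a value of $\xi$ with $\phi(\xi)\le1$, and put
$p=x+\xi$. Then $p\in p_0+\sum_j\bZ e_j\subset M$. Both terms of $\phi$ are nonnegative, so each is at most
$1$ at $\xi$. This says that $p\in F$ and that \eqref{eq:second} holds, which proves the claim.

Finally, $\lambda\ge\log12>2.48$, $J\le2.74\lambda+1$ and $\sqrt{2\log r}\le\lambda$. Adding
\eqref{eq:first} and \eqref{eq:second} we find
$$
\ip{a_i}{p-x_0}\le28(2.74\lambda+1)\lambda+3\lambda\le90\lambda^2 .
$$
Our list is closed under negation and $\lambda=\log(6(m+d))$, so this is the required bound.
\end{proof}

\begin{remark}
The two logarithms have different origins. One is the number $J$ of iterations in Proposition
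\ref{prop:gauss}. The other comes from bounding a single summand of $\Phi$ by the whole sum. Neither
depends on the number of facets of $P$.
\end{remark}

\section{Long polytopes and the multiplication map}\label{sec:main}
We now prove the covering theorem and deduce Theorem \ref{thm:main}. A point $z\in P+Q$ has many
decompositions $z=x+y$. We want to round $x$ to a lattice point of $P$ and to make the opposite change in
$y$. For this $y$ needs room inside $Q$, in the directions of the face of $P$ that contains $x$. The first
lemma supplies a suitable decomposition.

For a linear functional $\eta$ and a polytope $Q$ with nonempty interior, define the \emph{cap}
$$
Q_\eta=\{y\in Q:\ \eta(y)\ge h_Q(\eta)-1\}.
$$
It is a convex body, and it contains the face $Q^\eta$.

\begin{lemma}\label{lem:centre}
Let $P$ and $Q$ be polytopes in $\bR^d$, where $Q$ has nonempty interior. For every interior point $z$ of
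$P+Q$ there are a linear functional $\eta$ and a point $x\in P^\eta$ such that
$z=x+\operatorname{cen}(Q_\eta)$.
\end{lemma}

\begin{proof}
Identify $\bR^d$ with its dual by the standard inner product. The points of $Q_\eta$ that satisfy the
defining inequality strictly are dense in $Q_\eta$. It follows that $Q_\eta$ depends continuously on $\eta$
in the Hausdorff metric. By Section \ref{sec:convex}, so does its centre.

For $v\in\bR^d$ let $x(v)$ be the point of $P$ nearest to $v$, and put $\eta(v)=v-x(v)$. Then
$x(v)\in P^{\eta(v)}$, and
$$
f(v)=x(v)+\operatorname{cen}(Q_{\eta(v)})-z
$$
is a bounded continuous function of $v$. We must show that it has a zero. Choose $\rho>0$ such that $P+Q$
contains the ball of radius $\rho$ about $z$. The centre of a cap lies in the cap. So for $\eta=\eta(v)$ we
have
$$
\ip{\eta}{f(v)}\ge h_P(\eta)+h_Q(\eta)-1-\ip{\eta}{z}\ge\rho\,|\eta|-1 .
$$
Since $v-\eta(v)$ is bounded, it follows that $\ip{v}{f(v)}>0$ on a sphere $|v|=R$ of large radius. If $f$
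had no zero, the map $v\mapsto-Rf(v)/|f(v)|$ would be a continuous self-map of the ball $|v|\le R$ without a
fixed point. This contradicts Brouwer's theorem.
\end{proof}

\begin{theorem}\label{thm:cover}
Let $P\subset M_\bR$ be a lattice polytope of dimension at most $d$, and let $Q$ be a polytope that is
$c(d)$-long over $P$. Then
$$
P+Q=\bigcup_{p\in P\cap M}(p+Q).
$$
\end{theorem}

\begin{proof}
There is nothing to prove if $P$ is a point. As $c$ is increasing, we may assume that $\dim P=d\ge1$. Put
$t=c(d)$.

We first reduce to polytopes of full dimension. Translate $P$ so that $0$ is a vertex, and let $V$ be its
span. Given $z\in P+Q$, translate $Q$ and $z$ together so that $z\in V$. Then $z\in P+(Q\cap V)$. By Lemma
\ref{lem:slice} we may replace $M$ by $M\cap V$ and $Q$ by $Q\cap V$. So it suffices to prove the theorem when
$M$ has rank $d$ and $Q$ has nonempty interior. The union in the statement is closed and is contained in $P+Q$.
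It is therefore enough to show that it contains every interior point $z$ of $P+Q$.

By Lemma \ref{lem:centre} we can write $z=x+y$ with $x\in P^\eta$ and $y=\operatorname{cen}(Q_\eta)$. Give
$M_\bR$ the inner product for which the minimal ellipsoid of $Q_\eta$ is a ball of radius $t/2$. Let $e$ be the
primitive vector of an edge of $P^\eta$. By Lemma \ref{lem:segments} this ball contains a translate of $[0,te]$,
so $|e|\le1$.

Let $u_1,\dots,u_m$ and $\gamma_1,\dots,\gamma_m$ be given by Theorem \ref{thm:john} for $Q_\eta$. In particular
$y+\frac t2u_i\in Q$, and
$$
6(m+d)\le3d(d+5)\le(5d)^2 .
$$
Apply Theorem \ref{thm:round} to the lattice polytope $P^\eta$, the point $x$ and the vectors $u_i$. It gives a
point $p\in P^\eta\cap M$ with
$$
|\ip{u_i}{x-p}|\le360\log^2(5d)=\frac{t}{2d}\qquad\text{for } i=1,\dots,m.
$$
Hence the numbers
$$
\mu_i=\gamma_i\Bigl(\frac1d+\frac2t\,\ip{u_i}{x-p}\Bigr)
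$$
are nonnegative. The identities of Theorem \ref{thm:john} give $\sum_i\mu_i=1$ and
$\frac t2\sum_i\mu_iu_i=x-p$. Therefore
$$
z-p=y+(x-p)=\sum_i\mu_i\Bigl(y+\frac t2\,u_i\Bigr)
$$
is a convex combination of points of $Q$, and $z\in p+Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ and $Q$ be the polytopes of $L$ and $L'$. By Proposition \ref{prop:dictionary}, $Q$ is $c(d)$-long over
$P$. By Theorem \ref{thm:cover}, for every $z\in(P+Q)\cap M$ there is a point $p\in P\cap M$ with
$z-p\in Q\cap M$. The section of $L\otimes L'$ of weight $z$ is the product of the sections of weights $p$ and
$z-p$.
\end{proof}

The hypothesis on $L'$ need not be strengthened if one multiplies by many nef bundles at once.

\begin{corollary}
Let $X$ be a projective toric variety of dimension $n\ge1$, and let $L'$ have degree at least $c(n)$ on every
invariant curve. Then for every $k$ and all nef line bundles $L_1,\dots,L_k$ the map
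$$
H^0(L_1)\otimes\dots\otimes H^0(L_k)\otimes H^0(L')\longrightarrow H^0(L_1\otimes\dots\otimes L_k\otimes L')
$$
is surjective.
\end{corollary}

\begin{proof}
The bundle $L_k\otimes L'$ satisfies the same hypothesis as $L'$. Apply Theorem \ref{thm:main} and use induction
on $k$.
\end{proof}

\section{Constructible sheaves and syzygies}\label{sec:syz}
In this last section we derive Theorem \ref{thm:syz} from Theorem \ref{thm:cover}. The part of the
coherent-constructible correspondence \cite{Bo, FLTZ} that we need is elementary, and we verify it directly. Our
reference for sheaves is \cite{KS}.

For a polytope $K$ in a real vector space, let $\bC_K$ be the constant sheaf on $K$ extended by zero. An inclusion
$K'\subset K$ gives a restriction map $\bC_K\to\bC_{K'}$. If $s$ is a linear map, the nonempty fibres of $s|_K$ are
compact and convex. Proper base change then shows that
\begin{equation}\label{eq:push}
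s_!\,\bC_K=\bC_{s(K)},\qquad R^js_!\,\bC_K=0\quad\text{for } j>0,
\end{equation}
compatibly with restriction maps.

\begin{proof}[Proof of Theorem \ref{thm:syz}]
Let $P_i$ be the polytope of $L_i$ and $Q$ that of $L'$. Consider the complex of vector bundles
$$
\cK=\bigotimes_{i=1}^q\bigl[\,H^0(X,L_i)\otimes\cO_X\to L_i\,\bigr]\otimes L',
$$
where each bracket sits in degrees $0$ and $1$. The evaluation maps are surjective, so $\cK$ is quasi-isomorphic to
$\cM_{L_1}\otimes\dots\otimes\cM_{L_q}\otimes L'$. The terms of $\cK$ are sums of nef line bundles and have no higher
cohomology. So we must show that the complex $\Gamma(X,\cK)$ is exact in positive degrees.

This complex is graded by $M$. Its part of weight $z$ and degree $j$ has a basis indexed by the subsets
$I\subset\{1,\dots,q\}$ of size $j$, together with points $p_i\in P_i\cap M$ for $i\notin I$, such that
\begin{equation}\label{eq:term}
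z\in Q+\sum_{i\in I}P_i+\sum_{i\notin I}p_i .
\end{equation}
The differential is the alternating sum of the maps that forget one point $p_i$ and add $i$ to $I$.

Put $R=\frac1qQ$, and consider the complexes of sheaves on $M_\bR$
$$
\cF_i=\Bigl[\,\bC_{P_i+R}\longrightarrow\bigoplus_{p\in P_i\cap M}\bC_{p+R}\,\Bigr],
$$
placed in degrees $-1$ and $0$, with the restriction maps as differential. By Proposition \ref{prop:dictionary}, $R$
is $c(d)$-long over each $P_i$. Theorem \ref{thm:cover} says precisely that the differential of $\cF_i$ is injective
on every stalk. So $\cF_i$ has cohomology only in degree $0$. The same holds for the external tensor product
$\cG=\cF_1\boxtimes\dots\boxtimes\cF_q$ on $M_\bR^q$, since its stalks are tensor products of stalks.

Let $s:M_\bR^q\to M_\bR$ be the addition map. Because $Rs_!$ is a right derived functor, $Rs_!\,\cG$ has no cohomology
in negative degrees. The terms of $\cG$ are sums of constant sheaves on polytopes. By \eqref{eq:push} we may therefore
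compute $Rs_!\,\cG$ term by term. In degree $-j$ we get the sum of the constant sheaves on the polytopes that appear in
\eqref{eq:term}, taken over all $I$ of size $j$ and all $(p_i)_{i\notin I}$. The differentials are alternating sums of
restriction maps.

Thus the stalk of $Rs_!\,\cG$ at $z\in M$ is dual to the weight $z$ part of $\Gamma(X,\cK)$. The former is exact in
negative degrees, so the latter is exact in positive degrees.
\end{proof}

\begin{corollary}
Let $L$ and $L'$ be nef line bundles on a complete toric variety $X$, let $L$ have Iitaka dimension at most $d$, and let
$p\ge0$. Suppose that $L'\cdot C\ge(p+1)\,c(d)$ for every invariant curve with $L\cdot C>0$. Then the graded module
$$
N=\bigoplus_{k\ge0}H^0(X,L'\otimes L^k)
$$
over $S=\operatorname{Sym}H^0(X,L)$ is generated in degree $0$, and its minimal free resolution is linear for $p$ steps.
That is, $\operatorname{Tor}_i^S(N,\bC)_{i+k}=0$ for $0\le i\le p$ and $k\ge1$.
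\end{corollary}

\begin{proof}
Put $W=H^0(X,L)$ and $L''=L'\otimes L^{k-1}$. The group in question is a Koszul cohomology group \cite{Gr}. It is the
cokernel of the map on global sections induced by the surjection in
$$
0\to\textstyle\bigwedge^{i+1}\cM_L\otimes L''\to\bigwedge^{i+1}W\otimes L''\to
\bigwedge^{i}\cM_L\otimes L\otimes L''\to0 .
$$
It therefore embeds in $H^1(X,\bigwedge^{i+1}\cM_L\otimes L'')$. This is a direct summand of
$H^1(X,\cM_L^{\otimes(i+1)}\otimes L'')$, which vanishes by Theorem \ref{thm:syz}.
\end{proof}

\end{document}
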